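\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ser}{\mathcal{S}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\OG}{\mathrm{OG}}
\newcommand{\ShST}{\mathrm{ShST}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\q}{\mathfrak{q}}

\title{Shifted tableau crystals, the orthogonal Grassmannian, and the queer Gaudin model}
\author{Claude}
\date{Autonomous unpublished manuscript}

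\begin{document}
\maketitle

\begin{abstract}
We show that the spectrum of the Gaudin model of the queer Lie superalgebra is an intersection of Schubert varieties in the orthogonal Grassmannian $\OG(n,2n+1)$. The spinor coordinates of the intersection points are the eigenvalues of explicit commuting elements of the Sergeev algebra. This gives a canonical decomposition of tensor products of polynomial $\q(r)$-modules, indexed by the solutions of Schubert problems, and a criterion for Schur $Q$-positivity. It also decomposes each irreducible polynomial $\q(r)$-module into pieces indexed by the vertices of a shifted tableau crystal, whose edges can be read from the eigenvalues.
\end{abstract}

\section{Introduction}

The shifted Littlewood--Richardson coefficients appear in both algebra and geometry. Up to powers of $2$, they are multiplicities for the queer Lie superalgebra $\q(r)$ \cite{Sergeev} and for spin representations of symmetric groups \cite{Stembridge}. They are also intersection numbers on the orthogonal Grassmannian $\OG=\OG(n,2n+1)$ \cite{Pragacz}. This agreement was established by computing each side in terms of Schur $P$-functions.

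The shifted tableau crystals of \cite{GLP}, axiomatized by Gillespie and Levinson \cite{GL}, arose on the geometric side, from real Schubert calculus on $\OG$. Their relation to representation theory, and to $\q(r)$ in particular, was raised as a question in \cite{GLP} and again in \cite{MT}.

In type A, the Gaudin model connects the two sides. Write $s_{ij}\in S_N$ for a transposition.

\begin{theorem}[Mukhin--Tarasov--Varchenko \cite{MTV1,MTV2}, Karp--Purbhoo \cite{KP}]\label{thm:A}
Let $z_1,\dots,z_N\in\C$ be distinct. On a Specht module, the operators $\sum_{i\ne j}s_{ij}/(z_j-z_i)$ generate the coordinate ring of the intersection of an $N$-dimensional Schubert variety in a Grassmannian with the osculating Schubert divisors at $-z_1,\dots,-z_N$. The Pl\"ucker coordinates correspond to explicit elements of $\C[S_N]$ that are polynomial in $z$.
\end{theorem}

This theorem explains the reality phenomena of the Shapiro--Shapiro conjecture. Gaudin eigenvectors also give a construction of Kashiwara crystals \cite{HKRW}. Purbhoo \cite{Pur1,Pur2} obtained reality and a tableau theory for $\OG$ by embedding it in an ordinary Grassmannian. To our knowledge, no corresponding theorem has connected $\OG$ with $\q(r)$. We prove one here.

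Let $\Ser_N$ be the Sergeev algebra, generated by $S_N$ and Clifford generators $c_1,\dots,c_N$. Its simple supermodules $S^\nu$ are indexed by strict partitions of $N$. Their dimensions are $d_\nu g^\nu$, where $g^\nu$ counts standard shifted tableaux and
\[d_\nu=2^{N-\lfloor \ell(\nu)/2\rfloor}.\]
For $X\subseteq[N]$ and a strict partition $\lambda$ of $|X|$, let $e^\lambda_X$ be the corresponding central idempotent of the subalgebra $\Ser_X$ on the indices $X$. For $z\in\C^N$, put
\begin{equation}\label{eq:beta}
\beta^\lambda(z)=\frac{|\lambda|!}{g^\lambda}\sum_{\substack{X\subseteq[N]\\|X|=|\lambda|}}e^\lambda_X\prod_{i\notin X}z_i,
\qquad\qquad
\xi_j=\sum_{i\ne j}\frac{(c_j-c_i)s_{ij}}{z_j-z_i}.
\end{equation}
The \textbf{Bethe algebra} $\B(z)\subseteq\Ser_N$ is generated by the $\beta^\lambda(z)$. The elements $\xi_j$ are defined when the $z_i$ are distinct. We call them the \textbf{queer Gaudin Hamiltonians}, since $(c_j-c_i)s_{ij}$ is a multiple of the odd Casimir tensor of $\q(r)$ acting on two copies of $\C^{r|r}$.

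On $\OG$ we have spinor coordinates $\Delta^\lambda$, Schubert varieties $\Omega_\lambda(t)$ of codimension $|\lambda|$ for the osculating flag at $t\in\C$, and Schubert varieties $\Omega^\nu$ of dimension $|\nu|$ for the flag at $\infty$. Section \ref{sec:background} gives the definitions. On the open cell of $\Omega^\nu$ we normalize $\Delta^\nu=|\nu|!/g^\nu$.

\begin{theorem}\label{thm:main}
Let $z\in\C^N$, let $\nu$ be a strict partition of $N$, and let $n\ge\nu_1$.
\begin{itemize}
\item[(i)] The algebra $\B(z)$ is commutative, and the $\beta^\lambda(z)$ satisfy the quadratic equations of the orthogonal Grassmannian.
\item[(ii)] Suppose the $z_i$ are distinct. Then $\xi_1^2,\dots,\xi_N^2$ generate $\B(z)$. The map $\Delta^\lambda\mapsto\beta^\lambda(z)$ is an isomorphism from the coordinate ring of the scheme
\[\Omega^\nu\cap\Omega_{(1)}(-z_1)\cap\dots\cap\Omega_{(1)}(-z_N)\]
to the image of $\B(z)$ in $\mathrm{End}(S^\nu)$. The module $S^\nu$ is free of rank $d_\nu$ over this ring.
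\item[(iii)] In general, let $w_1,\dots,w_h$ be the distinct values of the $z_i$, let $Y_j=\{i:z_i=w_j\}$, and let $\lambda^j$ be a strict partition of $|Y_j|$. The generalized eigenspaces of $\B(z)$ in $e^{\lambda^1}_{Y_1}\cdots e^{\lambda^h}_{Y_h}S^\nu$ correspond bijectively to the points $L$ of
\begin{equation}\label{eq:int}
\Omega^\nu\cap\Omega_{\lambda^1}(-w_1)\cap\dots\cap\Omega_{\lambda^h}(-w_h).
\end{equation}
On the space $E_L$ corresponding to $L$, the eigenvalue of $\beta^\mu(z)$ is $\Delta^\mu(L)$. Moreover $\dim E_L=d_\nu\, g^{\lambda^1}\cdots g^{\lambda^h}\,\mult(L)$, where $\mult(L)$ is the multiplicity of $L$ in \eqref{eq:int}.
\item[(iv)] If $z$ is real, the $\beta^\lambda(z)$ are self-adjoint, so the $E_L$ are mutually orthogonal eigenspaces.
\end{itemize}
\end{theorem}

Let $V(\lambda)$ denote the irreducible polynomial $\q(r)$-module of highest weight $\lambda$, taken up to parity shift. Our first consequence turns the agreement of multiplicities with intersection numbers into a decomposition.

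\begin{corollary}\label{cor:tensor}
For distinct $w_1,\dots,w_h\in\C$, the Bethe algebra acts on $V(\lambda^1)\otimes\dots\otimes V(\lambda^h)$ and commutes with $\q(r)$. Its generalized eigenspaces are indexed by pairs $(\nu,L)$, where $|\nu|=\sum_j|\lambda^j|$, $\ell(\nu)\le r$, and $L$ is a point of \eqref{eq:int}. The space indexed by $(\nu,L)$ is a direct sum of
\[2^{\sum_j\lceil\ell(\lambda^j)/2\rceil-\lceil\ell(\nu)/2\rceil}\,\mult(L)\]
copies of $V(\nu)$.
\end{corollary}

The second consequence is the orthogonal counterpart of the positivity theorem of \cite{KP}.

\begin{corollary}\label{cor:positive}
Let $\tau\neq0$ be a polynomial tau function of the BKP hierarchy. Suppose that its specialization at $2p_1=t$, $p_3=p_5=\dots=0$ is monic and has only real, nonpositive roots. Then $\tau$ is Schur $Q$-positive. If all the roots are negative, the partitions occurring in $\tau$ are exactly those contained in a single strict partition.
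\end{corollary}

Finally, the crystal $\ShST(\nu,r)$ of \cite{GLP,GL} can be recovered from the spectrum. For a weight $\mu$, write $\ell(\mu)$ for its number of nonzero entries.

\begin{theorem}\label{thm:crystal}
Fix real numbers $w_1<\dots<w_r$. Let the Bethe algebra act on the $\mu$ weight space of $V(\nu)$, with $\mu_j$ of the points $z_i$ placed at $w_j$. Its eigenspaces give a decomposition
\[V(\nu)=\bigoplus_{T\in\ShST(\nu,r)}V_T,\qquad \dim V_T=2^{\ell(\wt T)-\lfloor\ell(\nu)/2\rfloor},\]
where $V_T$ has weight $\wt T$. The joint eigenvalues $L_T\in\OG$ have the following properties.
\begin{itemize}
\item[(a)] We have $F_i'(T)=T'$ if and only if $L_T$ is carried to $L_{T'}$ when one point moves along the real line from $w_i$ to $w_{i+1}$.
\item[(b)] Two tableaux lie in the same $\{i,i'\}$-string if and only if their eigenvalues have the same limit when $w_i$ and $w_{i+1}$ collide.
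\item[(c)] The data in (a) and (b), together with the weights, determine the operators $F_i$.
\end{itemize}
\end{theorem}

\begin{remark}
The formula for $\beta^\lambda$ is modeled on that of \cite{KP}; see also \cite{ALTZ}. Our proof follows a different route. We obtain all the $\beta^\lambda$ from one central element of Wang's double affine Hecke--Clifford algebra \cite{Wang}, and we recognize this element as a limit of BKP solitons. The approach is suggested by the type A relations among Cherednik algebras, Calogero--Moser spaces and Schubert cells \cite{Wilson,EG,Bellamy}. The proofs of Theorem \ref{thm:main} and its two corollaries do not use Theorem \ref{thm:A}. Theorem \ref{thm:crystal} also uses Purbhoo's results.
\end{remark}

Section \ref{sec:background} collects the facts we need about $\Ser_N$ and $\OG$. In Section \ref{sec:bethe} we construct the central element and deduce the algebraic properties of $\B(z)$. Section \ref{sec:spectrum} computes the spectrum and proves Theorem \ref{thm:main} and its corollaries. Section \ref{sec:crystal} treats the crystals.

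\section{Background}\label{sec:background}

All partitions are strict. We write $\Gamma=\C[p_1,p_3,p_5,\dots]$ for the ring spanned by the Schur $Q$-functions.

\subsection{The Sergeev algebra}

The defining relations of $\Ser_N$ are those of $S_N$, together with
\[c_i^2=1,\qquad c_ic_j=-c_jc_i\quad(i\ne j),\qquad \pi c_i\pi^{-1}=c_{\pi(i)}\quad(\pi\in S_N).\]
The $c_i$ are odd and the permutations are even. The following facts are standard; see \cite{Sergeev,WW}.

\begin{itemize}
\item[(S1)] The superalgebra $\Ser_N$ is semisimple, and $\dim S^\nu=d_\nu g^\nu$. Even central elements act on $S^\nu$ by scalars. The algebra $\mathrm{End}_{\Ser_N}(S^\nu)$ has dimension $1$ if $\ell(\nu)$ is even and $2$ if it is odd.
\item[(S2)] The idempotent $e^\lambda_X$ is nonzero on $S^\nu$ if and only if $\lambda\subseteq\nu$.
\item[(S3)] Let $p_\pi$ be the power sum of the cycle type of $\pi$. Summing over the permutations with only odd cycles,
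\[\sum_\pi \mathrm{tr}(\pi|S^\nu)\,p_\pi=2^{-\lfloor\ell(\nu)/2\rfloor}N!\,Q_\nu.\]
\item[(S4)] The algebra $\Ser_N$ acts on the right of $(\C^{r|r})^{\otimes N}$, commuting with $\q(r)$. The module $(\C^{r|r})^{\otimes N}\otimes_{\Ser_N}S^\nu$ is $V(\nu)$ if $\ell(\nu)\le r$, and is zero otherwise. Its $\mu$ weight space is identified with the $S_{\mu_1}\times\dots\times S_{\mu_r}$-invariants in $S^\nu$.
\end{itemize}

The permutations and the $c_i$ generate a finite group, so we can give $S^\nu$ an inner product in which they are unitary. Each $e^\lambda_X$ is then an orthogonal projection. This already proves Theorem \ref{thm:main}(iv).

\subsection{Spinor coordinates}

Define operators $\phi_m$ on $\Gamma$ by
\[\sum_{m\in\mathbb Z}\phi_mk^m=e^{\eta(k)}\exp\Big(-\sum_{j\text{ odd}}k^{-j}\frac{\partial}{\partial p_j}\Big),\qquad \eta(k)=2\sum_{j\text{ odd}}\frac{p_jk^j}{j}.\]
They satisfy $\phi_m\phi_l+\phi_l\phi_m=2(-1)^m\delta_{m,-l}$, and $Q_\lambda=\phi_{\lambda_1}\cdots\phi_{\lambda_\ell}1$ \cite{Jing,You}. A \textbf{BKP tau function} is a power series $\tau$ in the $p_j$ such that
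\begin{equation}\label{eq:BKP}
\sum_{m}(-1)^m\phi_m\tau\otimes\phi_{-m}\tau=\tau\otimes\tau.
\end{equation}
Each coefficient of \eqref{eq:BKP} is a quadratic equation in finitely many coefficients of $\tau$.

Let $W$ be the span of $\phi_{-n},\dots,\phi_n$, with the symmetric form given by the anticommutator. Its spin module is $\Gamma_n=\mathrm{span}\{Q_\lambda:\lambda_1\le n\}$. A maximal isotropic subspace $L\subset W$ annihilates a unique line in $\Gamma_n$, spanned by
\[\tau_L=\sum_\lambda\Delta^\lambda(L)Q_\lambda.\]
This embeds $\OG$ in $\mathbb P(\Gamma_n)$, and the image consists of the nonzero solutions of \eqref{eq:BKP} in $\Gamma_n$ \cite{DJKM,You}. The $\Delta^\lambda$ are the \textbf{spinor coordinates}.

The operator $D=\frac12\,\partial/\partial p_1$ satisfies $[D,\phi_m]=\phi_{m-1}$. Hence $DQ_\lambda$ is the sum of the $Q_\mu$ with $\mu$ obtained by removing a box from $\lambda$. If we identify $\phi_m$ with $u^{n+m}/(n+m)!$, then $W$ is the space of polynomials of degree at most $2n$, and $e^{tD}$ acts as the translation $u\mapsto u+t$. Write $e^{tD}\tau_L=\sum_\lambda\Delta^\lambda(t)Q_\lambda$.

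The Schubert cells for the flag given by order of vanishing at $t$, and for the flag given by degree, are
\begin{align*}
\Omega^\circ_\lambda(t)&=\{L:\Delta^\lambda(t)\ne0,\text{ and }\Delta^\mu(t)=0\text{ unless }\mu\supseteq\lambda\},\\
\X_\nu&=\{L:\Delta^\nu\ne0,\text{ and }\Delta^\mu=0\text{ unless }\mu\subseteq\nu\}.
\end{align*}
Their closures are $\Omega_\lambda(t)$ and $\Omega^\nu$. The cell $\X_\nu$ is an affine space of dimension $N=|\nu|$. With the normalization $\Delta^\nu=N!/g^\nu$, the $\Delta^\lambda$ generate its coordinate ring.

\subsection{The Wronski map}

Set
\[P_L(t)=\Delta^\varnothing(t)=\sum_\lambda\Delta^\lambda(L)\,\frac{g^\lambda t^{|\lambda|}}{|\lambda|!}.\]
This is the specialization in Corollary \ref{cor:positive}. (Its square is proportional to the Wronskian of $L$ \cite{Pur1}.) If $L\in\X_\nu$, then $P_L$ is monic of degree $N$. If $L\in\Omega_\lambda^\circ(t)$, then $P_L$ vanishes at $t$ to order exactly $|\lambda|$.

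Let $R_z$ be the coordinate ring of the scheme-theoretic fibre of $L\mapsto P_L$ in $\X_\nu$ over $\prod_i(t+z_i)$. The following facts are standard, and we include the short proof.

\begin{lemma}\label{lem:wronski}
\begin{itemize}
\item[(i)] The map from $\X_\nu$ to the space of monic polynomials of degree $N$ is finite and flat of degree $g^\nu$.
\item[(ii)] As a set, $\mathrm{Spec}\,R_z$ is the disjoint union of the intersections \eqref{eq:int} over all $\lambda^1,\dots,\lambda^h$. A point $L$ of \eqref{eq:int} lies in each $\Omega^\circ_{\lambda^j}(-w_j)$, and $R_z$ has length $g^{\lambda^1}\cdots g^{\lambda^h}\mult(L)$ at $L$.
\end{itemize}
\end{lemma}

\begin{proof}
The first two assertions of (ii) follow by comparing the degree of $P_L$ with its orders of vanishing. In particular, the only point over $t^N$ is the line through $Q_\nu$. The map is homogeneous for the positive grading $\deg\Delta^\lambda=N-|\lambda|$, so it is finite. It is flat because both spaces are smooth.

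By the Chevalley formula, the $m$-th power of the hyperplane class is $\sum_{|\lambda|=m}g^\lambda[\Omega_\lambda]$. A fibre over a polynomial with distinct roots is the intersection of $\Omega^\nu$ with $N$ hyperplanes, so it has length $g^\nu$.

The condition that $P_L$ vanish to order at least $m$ at $t$ is given by $m$ linear forms. It defines a subscheme $Z_m(t)\subset\OG$ supported on $\bigcup_{|\lambda|=m}\Omega_\lambda(t)$. This subscheme is therefore a complete intersection. Since the Schubert classes are independent, its cycle is $\sum_{|\lambda|=m}g^\lambda[\Omega_\lambda(t)]$. Now $\mathrm{Spec}\,R_z$ is the proper intersection of $\X_\nu$ with the schemes $Z_{|Y_j|}(-w_j)$. All of these are Cohen--Macaulay, so the local lengths equal the intersection multiplicities of their cycles \cite[\S8.2]{Fulton}.
\end{proof}

\section{The Bethe algebra}\label{sec:bethe}

\subsection{A double affine algebra}

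Let $F=\C(k_1,\dots,k_N)[a_1,\dots,a_N]$. Let $A=F\otimes\Ser_N$ be the crossed product in which permutations permute the indices of the $k_i$ and the $a_i$, while $c_i$ anticommutes with $k_i$ and commutes with all the other variables.

Write $c_I$ for the ordered product of the $c_i$ with $i\in I$. The elements $c_I\pi$ act on the $k_i$ by distinct signed permutations. Hence
\begin{equation}\label{eq:centralizer}
\text{the centralizer of $k_1,\dots,k_N$ in $A$ is $F$.}
\end{equation}
The \textbf{identity component} of an element of $A$ is the sum of its terms with $\pi=1$. For $i\ne j$, define
\[r_{ij}=\Big(\frac1{k_i-k_j}-\frac1{k_i+k_j}\,c_ic_j\Big)s_{ij},\qquad
\sigma_{ij}=(1+c_ic_j)s_{ij},\qquad x_i=a_i+\sum_{j\ne i}r_{ij}.\]
The expression $r_{ij}$ goes back to Nazarov \cite{Nazarov}. Direct calculation shows that $r_{ij}$ commutes with every $c_l$, and that
\begin{equation}\label{eq:r}
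r_{ji}=-r_{ij},\qquad [k_j,r_{ij}]=-\sigma_{ij},\qquad
r_{ij}r_{ji}=\gamma_{ij}:=\frac1{(k_i-k_j)^2}+\frac1{(k_i+k_j)^2}.
\end{equation}
Thus the $x_i$ commute with the $c_l$, they are permuted by $S_N$, and
\begin{equation}\label{eq:kx}
[k_j,x_i]=-\sigma_{ij}\quad(i\ne j),\qquad [k_j,x_j]=\sum_{i\ne j}\sigma_{ij}.
\end{equation}

\begin{lemma}\label{lem:commute}
The $x_i$ commute with each other. For every polynomial $G$,
\begin{equation}\label{eq:kG}
[k_j,G(x)]=\sum_{i\ne j}\frac{G-s_{ij}(G)}{x_j-x_i}\,\sigma_{ij}.
\end{equation}
\end{lemma}

\begin{proof}
Let $i\ne j$. If $l\notin\{i,j\}$, then $[k_l,[x_i,x_j]]=0$ by \eqref{eq:kx}, because $\sigma_{il}$ commutes with $x_j$ and $\sigma_{jl}$ commutes with $x_i$. For $l=j$ we get
\[[k_j,[x_i,x_j]]=-[\sigma_{ij},x_j]+[x_i,\sigma_{ij}]=(x_j-x_i)\sigma_{ij}+(x_i-x_j)\sigma_{ij}=0.\]
The case $l=i$ is symmetric. By \eqref{eq:centralizer}, $[x_i,x_j]$ equals its identity component, which is $r_{ij}r_{ji}-r_{ji}r_{ij}=0$. Formula \eqref{eq:kG} follows from \eqref{eq:kx} and the Leibniz rule.
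\end{proof}

Let $\HH\subset A$ be the subalgebra generated by the $x_i$, the $k_i$ and $\Ser_N$. This is a realization of the algebra of \cite{Wang}. The relations above show that the monomials $x^\alpha c_I\pi k^\kappa$ span $\HH$. They are linearly independent, since their terms of top degree in the $a_i$ are $a^\alpha c_I\pi k^\kappa$.

We can therefore identify the left module $M=\HH/\sum_j\HH k_j$ with $\C[z_1,\dots,z_N]\otimes\Ser_N$. On it, $x_i$ acts by $z_i$ and $c_i$ acts by left multiplication. A permutation acts diagonally, by $\hat\pi(G\otimes y)=\pi(G)\otimes\pi y$, and
\begin{equation}\label{eq:dunkl}
k_j(G\otimes y)=\sum_{i\ne j}\frac{G-s_{ij}(G)}{z_j-z_i}\otimes\sigma_{ij}y.
\end{equation}

A central element $Z\in\HH$ acts on $M$ commuting with the $z_i$ and with right multiplication by $\Ser_N$. So it acts as left multiplication by $\ev(Z):=Z(1\otimes1)$ in the ordinary tensor product algebra $\C[z]\otimes\Ser_N$. In particular, $\ev$ is an algebra homomorphism on the center of $\HH$.

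\subsection{A central tau function}

Put $f(k)=\eta'(k)=2\sum_{j\text{ odd}}p_jk^{j-1}$, and define
\[\Theta=\prod_{i=1}^N\big(x_i+f(k_i)\big).\]
This is a series in the $p_j$ with coefficients in $\HH$.

\begin{proposition}\label{prop:wick}
The coefficients of $\Theta$ are central in $\HH$, and
\begin{equation}\label{eq:wick}
\Theta=\sum_{\mathcal M}\ \prod_{\{i,j\}\in\mathcal M}\gamma_{ij}\prod_{i\text{ unmatched}}\big(a_i+f(k_i)\big),
\end{equation}
where $\mathcal M$ runs over the partial matchings of $[N]$.
\end{proposition}

\begin{proof}
First take $f=0$. The product $x_1\cdots x_N$ commutes with $\Ser_N$, and by \eqref{eq:kG} it commutes with every $k_j$. So it is central, and by \eqref{eq:centralizer} it equals its identity component.

Expand the product by choosing, for each $i$, either $a_i$ or one of the $r_{ij}$. In the second case, draw an edge $\{i,j\}$. A connected component with $m$ vertices has at most $m$ edges. Suppose that the corresponding transpositions multiply to the identity, and multiply them one at a time. Each changes the number of cycles by $\pm1$. The $m-1$ edges that join previously disconnected pieces all decrease this number, so there must be at least $2m-2$ edges. Hence $m\le2$.

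A component with one vertex contributes $a_i$. A component with two vertices contributes $r_{ij}r_{ji}=\gamma_{ij}$. Factors from different components commute, so \eqref{eq:wick} holds when $f=0$.

Now give the $p_j$ complex values, almost all zero. Since $f$ is even, $a_i\mapsto a_i+f(k_i)$ defines an automorphism of $A$ that fixes the $k_i$ and $\Ser_N$. It sends $x_i$ to $x_i+f(k_i)$, so it preserves $\HH$ and sends $x_1\cdots x_N$ to $\Theta$. Both assertions follow.
\end{proof}

\begin{proposition}\label{prop:BKP}
The series $\Theta$ satisfies \eqref{eq:BKP}.
\end{proposition}

\begin{proof}
By \eqref{eq:wick}, we may take the $a_i$ and $k_i$ to be generic complex numbers. Put $\rho(k,l)=(k-l)/(k+l)$. For generic $k_i,l_i$ and arbitrary $b_i$, the $N$-soliton function
\[\tau=\sum_{I\subseteq[N]}\ \prod_{i\in I}b_ie^{\eta(k_i)-\eta(l_i)}\prod_{\substack{i,j\in I\\i<j}}A_{ij},\qquad
A_{ij}=\frac{\rho(k_i,k_j)\rho(l_i,l_j)}{\rho(k_i,l_j)\rho(l_i,k_j)},\]
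satisfies \eqref{eq:BKP} \cite{DJKM}. We take a long-wave limit, as in \cite{AS}.

Set $l_i=k_i-\epsilon$ and $b_i=-e^{\epsilon a_i}$. Then $b_ie^{\eta(k_i)-\eta(l_i)}=-(1+u_i)$ and $A_{ij}=1+v_{ij}$, where
\[u_i=\epsilon\big(a_i+f(k_i)\big)+O(\epsilon^2),\qquad v_{ij}=\epsilon^2\gamma_{ij}+O(\epsilon^3).\]
The second estimate holds because $\partial_k\partial_l\log\rho(k,l)=(k-l)^{-2}+(k+l)^{-2}$.

By inclusion--exclusion, $(-1)^N\tau$ is the sum of the squarefree monomials in the $u_i$ and $v_{ij}$ in which every index occurs. Each such monomial has order at least $N$ in $\epsilon$, with equality exactly when every index occurs once. So $(-\epsilon)^{-N}\tau$ tends coefficientwise to \eqref{eq:wick}. The limit satisfies \eqref{eq:BKP}.
\end{proof}

\subsection{Evaluation in the Sergeev algebra}

For a set $B\subseteq[N]$ of odd size $b$, with largest element $m$, let
\[C_B=\sum\sigma_{i_1m}\sigma_{i_2m}\cdots\sigma_{i_{b-1}m},\]
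summed over all orderings $i_1,\dots,i_{b-1}$ of $B\setminus\{m\}$. These elements are even, so those with disjoint index sets commute. Let $\theta_X$ be the sum of $\prod_B(2p_{|B|}C_B)$ over all set partitions of $X$ into blocks $B$ of odd size.

\begin{proposition}\label{prop:ev}
We have
\begin{equation}\label{eq:ev}
\ev(\Theta)=\sum_{X\subseteq[N]}\theta_X\prod_{i\notin X}z_i=\sum_\lambda\beta^\lambda(z)Q_\lambda.
\end{equation}
Applying $e^{tD}$ to this expression replaces each $z_i$ by $z_i+t$.
\end{proposition}

\begin{proof}
Apply the commuting factors of $\Theta$ to $1\otimes1$ in the order $1,2,\dots,N$. We claim that the result after $m$ factors is $\sum_{X\subseteq[m]}z_{[m]\setminus X}\otimes\theta_X$, where $z_Y=\prod_{i\in Y}z_i$.

For $Y\subseteq[m-1]$, formula \eqref{eq:dunkl} gives
\[k_m(z_Y\otimes y)=-\sum_{i\in Y}z_{Y\setminus\{i\}}\otimes\sigma_{im}y.\]
So for odd $b$, the operator $k_m^{b-1}$ removes a subset $B'\subseteq Y$ of size $b-1$ in all possible ways, and multiplies $y$ by $C_{B'\cup\{m\}}$. Thus $f(k_m)$ creates the block containing $m$, while $x_m$ leaves $m$ outside $X$. This proves the claim by induction, and with it the first equality.

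A singleton block has weight $2p_1$. So $z_i$ and $p_1$ occur only through $z_i+2p_1$, which proves the assertion about $e^{tD}$.

It remains to compute $\theta_X$, and we may assume $X=[N]$. Since $\Theta$ is central, the value $\theta_{[N]}$ of $\ev(\Theta)$ at $z=0$ is even and central in $\Ser_N$. It therefore acts on $S^\nu$ by a scalar, which we find by taking the trace.

We have $\sigma_{im}=s_{im}+c_is_{im}c_i$, and conjugation by $c_i$ fixes $s_{jm}$ for $j\ne i,m$. The products $s_{i_1m}\cdots s_{i_{b-1}m}$ run once through the $b$-cycles on $B$. Hence $C_B$ is a sum of $2^{b-1}$ conjugates of each such cycle, by products of the $c_i$ with $i\in B$. By (S3),
\[\mathrm{tr}(\theta_{[N]}|S^\nu)=2^N\sum_\pi\mathrm{tr}(\pi|S^\nu)\,p_\pi=d_\nu N!\,Q_\nu.\]
Dividing by $\dim S^\nu$ gives $\theta_{[N]}=\sum_\nu(N!/g^\nu)\,e^\nu_{[N]}Q_\nu$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
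By Propositions \ref{prop:wick} and \ref{prop:ev}, the $\beta^\lambda(z)$ are images of central elements under the homomorphism $\ev$. So they commute. By Proposition \ref{prop:BKP}, $\sum_\lambda\beta^\lambda(z)Q_\lambda$ satisfies \eqref{eq:BKP}.
\end{proof}

\begin{example}
Let $\nu=(3,1)$. The cell $\X_\nu$ has the single equation $\Delta^{(2)}\Delta^{(3,1)}=\Delta^{(3)}\Delta^{(2,1)}$. Put $J=\sum_iz_i\,e^{(3)}_{[4]\setminus\{i\}}$. On $S^\nu$ we have
\[\beta^{(3,1)}=12,\qquad \beta^{(2)}=2\sum_{i<j}z_iz_j,\qquad \beta^{(3)}=6J,\qquad \beta^{(2,1)}=6\Big(\sum_iz_i-J\Big).\]
The equation becomes $J^2-(\sum_iz_i)J+\frac23\sum_{i<j}z_iz_j=0$. Its two roots give the $g^\nu=2$ solutions of the Schubert problem. Its discriminant is $\frac13\sum_{i<j}(z_i-z_j)^2$.
\end{example}

\subsection{The Gaudin Hamiltonians}

\begin{proposition}\label{prop:gaudin}
If the $z_i$ are distinct, then $\xi_1^2,\dots,\xi_N^2$ generate $\B(z)$.
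\end{proposition}

\begin{proof}
Let $K$ be the ring obtained from $\C[z]$ by inverting the differences $z_i-z_j$. Put $H_j=\sum_{i\ne j}\sigma_{ij}/(z_j-z_i)$, so that $\xi_j=c_jH_j$. Let $\mathcal C\subseteq K\otimes\Ser_N$ be the $K$-algebra generated by the $c_j$ and the $H_j$.

\textbf{Step 1: The $\beta^\lambda$ are central elements of $\mathcal C$.} The action of $\HH$ on $M$ is linear over symmetric polynomials, so it extends to $K\otimes\Ser_N$. By \eqref{eq:dunkl},
\[k_j=H_j-\sum_{i\ne j}\frac{1+c_ic_j}{z_j-z_i}\,\hat s_{ij}.\]
The operators $\hat\pi$ normalize $\mathcal C$. So each element of $\HH$ acts as $\sum_\pi y_\pi\hat\pi$ with $y_\pi\in\mathcal C$. Such an expression is unique, because the $\hat\pi$ are semilinear for distinct automorphisms of $K$. Central elements act $K$-linearly, so $\beta^\lambda\in\mathcal C$. Since $\beta^\lambda$ commutes with $k_j$, the $c_i$ and the $\hat s_{ij}$, it commutes with $H_j$.

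\textbf{Step 2: Clifford relations.} Take the terms with $\pi=1$ in the relations $c_ik_j=\pm k_jc_i$ and $[k_i,k_j]=0$. We find that $H_j$ anticommutes with $c_j$, that it commutes with the other $c_i$, and that $[H_i,H_j]=4c_ic_j/(z_i-z_j)^2$ for $i\neq j$. Therefore each $\xi_j$ anticommutes with every $c_i$, and
\[\xi_i\xi_j+\xi_j\xi_i=-\frac4{(z_i-z_j)^2}\qquad(i\ne j).\]
Since $\sigma_{ij}^2=2$, and $C_B$ is central in $\Ser_B$ by the proof of Proposition \ref{prop:ev}, we also have
\[-\xi_j^2=H_j^2=\sum_{i\ne j}\frac2{(z_i-z_j)^2}+\sum_{\substack{i<l\\i,l\ne j}}\frac{C_{\{i,l,j\}}}{(z_i-z_j)(z_l-z_j)}.\]
Multiplied by $\prod_{i\ne j}(z_i-z_j)$, the last sum is the coefficient of $2p_3$ in $e^{-z_jD}\ev(\Theta)$. Hence $\xi_j^2$ is a $K$-linear combination of $1$ and the $\beta^\lambda$. In particular it lies in $\B(z)$ and is central in $\mathcal C$.

\textbf{Step 3: A trace argument.} Put $\mathcal C_0=K[\xi_1^2,\dots,\xi_N^2]$. By Step 2, $\mathcal C$ is spanned over $\mathcal C_0$ by the antisymmetrized products of distinct elements from $c_1,\dots,c_N,\xi_1,\dots,\xi_N$. Write $\beta^\lambda=y+y'$, where $y\in\mathcal C_0$ and $y'$ involves only nonempty products.

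Take $z$ real with distinct coordinates. Then $\B(z)$ is diagonalizable on each $S^\nu$. Its joint eigenspaces are graded and stable under $\mathcal C$. On each of them, $y'=\beta^\lambda-y$ is a scalar. A nonempty antisymmetrized product has trace zero there: if its length is odd it is an odd operator, and if its length is even a cyclic rotation changes its sign. Thus $y'=0$ at all such $z$, and so $y'=0$ identically.
\end{proof}

\section{The spectrum of the Bethe algebra}\label{sec:spectrum}

We now finish the proof of the main theorem. As in \cite{MTV1}, the main point is to make $\C[z]\otimes S^\nu$ a module over the coordinate ring of the Schubert cell and to show that it is locally free.

\begin{proof}[Proof of Theorem \ref{thm:main}(ii) and (iii)]
Write $\mathcal O=\C[\X_\nu]$ and $M_\nu=\C[z]\otimes S^\nu$.

\textbf{Step 1: The ring $\mathcal O$ acts on $M_\nu$.} By (S2), $\beta^\lambda$ vanishes on $S^\nu$ unless $\lambda\subseteq\nu$, and $\beta^\nu$ acts as $N!/g^\nu$. For real $z$ the $\beta^\lambda(z)$ are simultaneously diagonalizable. By part (i), each joint eigenvalue is the coordinate vector of a point of $\X_\nu$. So a polynomial that vanishes on $\X_\nu$ vanishes on the operators $\beta^\lambda(z)$ for all real $z$, and hence identically in $z$.

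Thus $\Delta^\lambda\mapsto\beta^\lambda$ defines an action of $\mathcal O$ on $M_\nu$. By Proposition \ref{prop:ev}, the function $\Delta^\lambda(t)$ acts as $\beta^\lambda(z_1+t,\dots,z_N+t)$. In particular, $P_L(t)$ acts as $\prod_i(t+z_i)$. So the subring of $\mathcal O$ generated by the coefficients of $P_L$ acts as $\Lambda=\C[z]^{S_N}$.

\textbf{Step 2: Local freeness.} The module $M_\nu$ is free over $\Lambda$ of rank $N!\,d_\nu g^\nu$. By Lemma \ref{lem:wronski}, $\mathcal O$ is finite over $\Lambda$ of degree $g^\nu$. Hence $M_\nu$ is a maximal Cohen--Macaulay module over the polynomial ring $\mathcal O$. By the Auslander--Buchsbaum formula it is projective, and its rank is $N!\,d_\nu$.

\textbf{Step 3: Distinct points.} Write $S^\nu(z)$ for $S^\nu$ with the action of $\mathcal O$ at the point $z\in\C^N$. This action factors through $R_z$. If the $z_i$ are distinct, then
\[M_\nu\otimes_{\mathcal O}R_z=\bigoplus_{\pi\in S_N}S^\nu(\pi z).\]
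By \eqref{eq:beta}, conjugation by a permutation permutes the arguments of $\beta^\lambda$. So these $N!$ summands are isomorphic $R_z$-modules. Their sum is free of rank $N!\,d_\nu$ over the Artinian ring $R_z$, so each is free of rank $d_\nu$. In particular $R_z$ acts faithfully. Together with Proposition \ref{prop:gaudin}, this proves (ii).

\textbf{Step 4: Arbitrary points.} Let $y\in\mathcal O$. If the $z_i$ are distinct, Step 3 shows that the characteristic polynomial of $y$ on $S^\nu(z)$ is the $d_\nu$-th power of its characteristic polynomial on $R_z$. Both sides depend polynomially on $z$, the second by flatness. So they agree for all $z$.

Choose $y$ to separate the points of $\mathrm{Spec}\,R_z$. We see that each such point $L$ has a generalized eigenspace $E_L\subseteq S^\nu$, whose dimension is $d_\nu$ times the length of $R_z$ at $L$. By Lemma \ref{lem:wronski}(ii), this is the dimension stated in (iii).

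\textbf{Step 5: The Schubert conditions.} Let $|\lambda|=|Y_j|$. After we subtract $w_j$ from every $z_i$, only the term $X=Y_j$ survives in \eqref{eq:beta}. So $\Delta^\lambda(-w_j)$ acts as a nonzero multiple of the idempotent $e^\lambda_{Y_j}$. This idempotent is therefore the identity on $E_L$ if $\Delta^\lambda(-w_j)$ is nonzero at $L$, and is zero on $E_L$ otherwise.

Since $P_L$ vanishes at $-w_j$ to order $|Y_j|$, the first case occurs exactly when $L\in\Omega^\circ_\lambda(-w_j)$. This proves (iii).
\end{proof}

\begin{remark}
For distinct real $z_i$, parts (ii) and (iv) show that $R_z$ is reduced and has only real points. This gives a new proof of the divisor case of Purbhoo's theorem \cite{Pur1}. In full, that theorem says that \eqref{eq:int} is transverse whenever the $w_j$ are real. For real $z$ it therefore shows that $\B(z)$ acts on $e^{\lambda^1}_{Y_1}\cdots e^{\lambda^h}_{Y_h}S^\nu$ through exactly the coordinate ring of \eqref{eq:int}. For non-real $z$ with repeated coordinates, we have determined the eigenvalues and their multiplicities, but we do not prove this isomorphism of rings.
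\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:tensor}]
Choose $z$ with $|Y_j|=|\lambda^j|$. Let $\varepsilon_j\in\Ser_{Y_j}$ be a primitive even idempotent in the block of $\lambda^j$, and put $\varepsilon=\varepsilon_1\cdots\varepsilon_h$. By (S4), the tensor product is $(\C^{r|r})^{\otimes N}\varepsilon$. By \eqref{eq:beta}, $\B(z)$ commutes with each $\Ser_{Y_j}$, so it acts on this space.

Let $\delta(\lambda)\in\{0,1\}$ be the parity of $\ell(\lambda)$. By (S1), $e^{\lambda^j}_{Y_j}$ is a sum of $2^{-\delta(\lambda^j)}\dim S^{\lambda^j}$ orthogonal idempotents, each conjugate to $\varepsilon_j$ by a homogeneous unit of $\Ser_{Y_j}$. So for a point $L$ of \eqref{eq:int},
\begin{equation}\label{eq:dim}
\dim\varepsilon E_L=\dim E_L\prod_j\frac{2^{\delta(\lambda^j)}}{\dim S^{\lambda^j}}=2^{\sum_j\lceil\ell(\lambda^j)/2\rceil-\lfloor\ell(\nu)/2\rfloor}\,\mult(L).
\end{equation}
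Let $e_L\in\B(z)$ be the idempotent projecting onto $E_L$. By (S1), the left module $\Ser_N\varepsilon e_L$ is a sum of $2^{-\delta(\nu)}\dim\varepsilon E_L$ copies of $S^\nu$, up to parity. Now apply (S4).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:positive}]
We have $\tau=\tau_L$ for a point $L$ of some cell $\X_\nu$, and $P_L=\prod_i(t+z_i)$ with all $z_i\ge0$. By Theorem \ref{thm:main}(iii), the coefficient of $Q_\lambda$ in $\tau$ is an eigenvalue of $\beta^\lambda(z)$ on $S^\nu$. This operator is a nonnegative combination of orthogonal projections, so the coefficient is nonnegative.

If all $z_i>0$, then $\beta^\lambda(z)$ is bounded below by a positive multiple of $\sum_Xe^\lambda_X$. This sum is even and central. By (S2), it acts on $S^\nu$ as a positive scalar whenever $\lambda\subseteq\nu$.
\end{proof}

\section{Recovering the shifted tableau crystal}\label{sec:crystal}

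We use the conventions of \cite{GL}. In particular, tableaux are in canonical form, so the first $i$ or $i'$ in reading order is unprimed. We need three facts from \cite{GLP,GL}.

\begin{itemize}
\item[(C1)] The tableau $F_i'(T)$ is the unique tableau with the same standardization as $T$ and with weight $\wt T-\alpha_i$, if there is one. Otherwise $F'_i(T)$ is undefined.
\item[(C2)] The operators act on the letters $i',i,(i+1)',i+1$ and commute with shifted jeu de taquin. On two letters, the tableaux of a fixed straight shape form a single string.
\item[(C3)] A string is either \textbf{collapsed} or \textbf{separated}. In a collapsed string $F_i=F_i'$. A separated string consists of two $F_i$-chains, and $F_i'$ maps the first bijectively to the second and is undefined on the second.
\end{itemize}

We also use Purbhoo's description of the real fibres, which is developed further in \cite{GLP2}.

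\begin{theorem}[Purbhoo \cite{Pur1,Pur2}]\label{thm:purbhoo}
For real $z$, every intersection \eqref{eq:int} is transverse. On the chamber $z_1\le\dots\le z_N$ there are continuous maps $z\mapsto L_U(z)$, one for each standard shifted tableau $U$ of shape $\nu$, whose values are all the points of $\mathrm{Spec}\,R_z$. They satisfy:
\begin{itemize}
\item[(i)] $L_U(z)\in\Omega^\circ_\lambda(-w_j)$, where $\lambda$ is the rectification shape of the subtableau $U|_{Y_j}$;
\item[(ii)] $L_U(z)=L_{U'}(z)$ if and only if, for every $j$, the subtableaux $U|_{Y_j}$ and $U'|_{Y_j}$ have the same shape and are dual equivalent.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:crystal}]
For a weight $\mu$, let $z(\mu)$ be the weakly increasing vector in which $w_j$ occurs $\mu_j$ times. For $T$ of weight $\mu$, set $L_T=L_{\std T}(z(\mu))$.

\textbf{Step 1: The decomposition.} Standardization is a bijection from the tableaux of weight $\mu$ to the standard tableaux $U$ such that every $U|_{Y_j}$ rectifies to a single row. A dual equivalence class with a one-row rectification has only one element. So by Theorem \ref{thm:purbhoo}, the $L_T$ are distinct, and they are exactly the points of \eqref{eq:int} with $\lambda^j=(\mu_j)$.

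The symmetrizer of $S_m$ generates the module $S^{(m)}$, so it is a primitive even idempotent in that block. Let $\varepsilon$ be the product of the symmetrizers of the sets $Y_j$. By (S4), the $\mu$ weight space of $V(\nu)$ is $\varepsilon S^\nu$. By Theorem \ref{thm:main}, it is the direct sum of the eigenspaces $V_T=\varepsilon E_{L_T}$. Their dimensions are given by \eqref{eq:dim}.

\textbf{Step 2: The primed operators.} Suppose $\mu_i>0$, and move the last coordinate of $Y_i$ from $w_i$ to $w_{i+1}$. This path runs inside the chamber from $z(\mu)$ to $z(\mu-\alpha_i)$.

Until the endpoint is reached, all Schubert conditions at $L_{\std T}(z)$ are single rows. By Lemma \ref{lem:wronski}(ii) and transversality, this point has length one in its fibre. So $L_{\std T}(z)$ is the unique continuous continuation of $L_T$.

Its endpoint is $L_{\std T}(z(\mu-\alpha_i))$. By Theorem \ref{thm:purbhoo}, this equals $L_{T'}$ if and only if $T'$ has weight $\mu-\alpha_i$ and $\std T'=\std T$. By (C1), this proves (a).

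\textbf{Step 3: The strings.} Let $w_i$ and $w_{i+1}$ approach a common value between them. The limit of $L_T$ is $L_{\std T}(z')$, where $z'$ has the blocks $Y_i$ and $Y_{i+1}$ merged.

By Theorem \ref{thm:purbhoo}(ii), two tableaux have the same limit exactly when they agree outside the letters $i',i,(i+1)',i+1$, and their subtableaux on these letters are dual equivalent. Rectification maps each such dual equivalence class bijectively to the two-letter tableaux of one straight shape. By (C2), these classes are the strings. This proves (b).

\textbf{Step 4: The unprimed operators.} By (C3), a string is separated precisely when its $F_i'$-edges form a perfect matching of its vertices. The one exception is a collapsed string with two vertices, which is recognized by $\wt_i+\wt_{i+1}=1$.

In a collapsed string, $F_i=F_i'$. In a separated string, the domain and the image of $F_i'$ are the two chains. There $F_i(T)$ is the vertex of weight $\wt T-\alpha_i$ on the same chain as $T$, if such a vertex exists. This proves (c).
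\end{proof}

\end{document}
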